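\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[unicode,bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\io}{\iota}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
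\newcommand{\gc}{\gtrsim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dx}{d\mathsf x}

\begin{document}

\title[Bochner--Riesz means on groups of Heisenberg type]
{Bochner--Riesz means on groups of Heisenberg type in an asymptotically optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $L^p$ spectral multiplier theorem with the sharp order of smoothness for the sub-Laplacian on every group of Heisenberg type, in a range of $p$ that is optimal to leading order in the dimension. On the Heisenberg group $\bbH_n$ the range is $\max\{p,p'\}\ge 2+\frac1n+\frac{3}{n(2n-1)}$, and no such theorem can hold below $2+\frac1n$. For all $p$, the critical Bochner--Riesz index of $\bbH_n$ exceeds the Euclidean index in dimension $d=2n+1$ by at most $\frac1{2d}$. For $n\ge2$ we show that an excess of order $1/d$ does occur, and that the critical index is positive as soon as $|\frac1p-\frac12|>\frac1{4d}$. The upper bounds combine the recent Euclidean local smoothing theorem with refined decoupling and a two-ends argument.
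\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=\R^{d_1}\times\R^{d_2}$ be a group of Heisenberg type \cite{Ka}. Its product is
\[
(x,u)\cdot(x',u')=(x+x',\,u+u'+\tfrac12[x,x']),\qquad
\mu\cdot[x,x']=\ip{J_\mu x}{x'},
\]
where the skew-symmetric matrices $J_\mu$ depend linearly on $\mu\in\R^{d_2}$ and satisfy $J_\mu^2=-|\mu|^2I$. The dimension $d_1$ is even, $d_2<d_1$, and $d_2=O(\log d_1)$ by the Radon--Hurwitz theorem. The Heisenberg group $\bbH_n$ is the case $d_1=2n$, $d_2=1$. Let $L=-\sum_{j=1}^{d_1}X_j^2$ be the sub-Laplacian, where $X_j$ is left-invariant and equals $\partial_{x_j}$ at the origin. We write
\[
d=d_1+d_2,\qquad s_p=\big|\tfrac1p-\tfrac12\big|.
\]

Fix a nonzero $\eta\in C_c^\infty((0,\infty))$. We ask for which $p$ and $\alpha$ the inequality
\begin{equation}\label{eq:mult}
\|F(\sqrt L)\|_{L^p(G)\to L^p(G)}\lc\sup_{t>0}\|\eta\,F(t\,\cdot)\|_{L^2_\alpha}
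\end{equation}
holds. We also ask for the critical index $\nu_G(p)$, the infimum of those $\nu\ge0$ for which $(1-L)_+^\nu$ is bounded on $L^p(G)$. The Bochner--Riesz conjecture for $\R^d$ says that the Euclidean critical index is
\[
\nu_d(p)=\max\{0,\,ds_p-\tfrac12\}.
\]

M\"uller and Stein \cite{MS} (for $\bbH_n$) and Hebisch \cite{He} proved \eqref{eq:mult} for $\alpha>d/2$. The condition $\alpha\ge ds_p$ is necessary \cite{MMN}, and Martini showed that $\nu_{\bbH_n}\ge\nu_d$ (see \cite[\S1]{MNSS}). Since $L^2_{1/2}$ contains unbounded functions, the condition $\alpha>ds_p$ can be sufficient only if $ds_p\ge\frac12$, that is, if
\begin{equation}\label{eq:nec}
\max\{p,p'\}\ge\frac{2d}{d-1}=2+\frac2{d-1}.
\end{equation}

Sufficiency is harder, partly because the Stein--Tomas restriction theorem has no counterpart on $\bbH_n$ \cite{Mu90}. For $d_2\ge2$, Niedorf \cite{Ni} proved that $\alpha>ds_p$ suffices when $\max\{p,p'\}\ge2+\frac4{d_2-1}$. The first sharp result on $\bbH_n$ with $1<p<\infty$ is due to M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}, whose range is
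\begin{equation}\label{eq:old}
\max\{p,p'\}\ge2+\frac6{d_1-1}.
\end{equation}
They conjectured the same range for all groups of Heisenberg type, and asked how far it can be enlarged. In high dimensions the exponent in \eqref{eq:old} is three times as far from $2$ as the one in \eqref{eq:nec}. We remove this factor. Put
\begin{equation}\label{eq:exponents}
d_*=\max\{\tfrac32,d_2\},\qquad p_1=2+\frac2{d_1},\qquad
p_G=p_1+\frac{4d_*}{d_1(d_1-1)}.
\end{equation}

\begin{theorem}\label{thm:mult}
Let $G$ be a group of Heisenberg type, let $1<p<\infty$, and suppose that $\max\{p,p'\}\ge p_G$. Then \eqref{eq:mult} holds for every $\alpha>ds_p$.
\end{theorem}

The range always contains \eqref{eq:old}. Moreover
\[
p_G-\frac{2d}{d-1}=O\Big(\frac{\log d}{d^2}\Big)
\]
uniformly over all groups of Heisenberg type, so the ratio of $p_G-2$ to its best possible value tends to $1$ as $d\to\infty$. On the Heisenberg group,
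\[
p_{\bbH_n}=\frac{2d}{d-1}+\frac3{n(2n-1)},
\]
which for $n\ge3$ is below the Stein--Tomas exponent $\frac{2(d+1)}{d-1}$.

\begin{corollary}\label{cor:BR}
For $p$ as in Theorem~\ref{thm:mult} and $\nu>ds_p-\frac12$, the operators $(1-R^{-2}L)_+^\nu$ and $(1-R^{-1}\sqrt L)_+^\nu$ are bounded on $L^p(G)$, uniformly in $R>0$. In particular $\nu_{\bbH_n}(p)=\nu_d(p)$ for these $p$.
\end{corollary}

For the remaining exponents we come within a small fraction of a derivative of the Euclidean answer.

\begin{theorem}\label{thm:allp}
For every $1<p<\infty$, inequality \eqref{eq:mult} holds when
$\alpha>\frac12+\nu_d(p)+\frac{2d_2-1}{2d}$, and
\[
\nu_G(p)\le\nu_d(p)+\frac{2d_2-1}{2d}.
\]
If $\max\{p,p'\}\le p_1$, then $\nu_G(p)\le(2d_2-1)s_p$.
\end{theorem}

Some excess over $\nu_d$ is unavoidable. Recall that $\nu_d(p)=0$ for $s_p\le\frac1{2d}$. On $\bbH_n$ with $n\ge2$, the critical index can vanish on at most half of this interval.

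\begin{theorem}\label{thm:lower}
Let $n\ge2$, $d=2n+1$ and $1<p<\infty$. Then
\[
\nu_{\bbH_n}(p)\ge\frac{4ds_p-1}{16d-8}.
\]
Hence Bochner--Riesz means of small positive order are unbounded on $L^p(\bbH_n)$ whenever $s_p>\frac1{4d}$.
\end{theorem}

Taking $s_p=\frac1{2d}$ here and using Theorem~\ref{thm:allp}, we obtain
\[
\frac1{16d-8}\le\sup_{1<p<\infty}\big(\nu_{\bbH_n}(p)-\nu_d(p)\big)\le\frac1{2d},\qquad n\ge2.
\]

As in \cite{MNSS}, the upper bounds come from a square function for the wave group. Fix a nonzero $\chi\in C_c^\infty((\frac12,2))$ and set
\[
\cG_\la f=\Big(\int_1^2\big|e^{it\sqrt L}\chi(t\sqrt L/\la)f\big|^2dt\Big)^{1/2},\qquad
\gamma(p)=\begin{cases}(d_2-1)s_p,&2\le p\le p_1,\\ d_1s_p-\frac12,&p_G\le p<\infty.\end{cases}
\]

\begin{theorem}\label{thm:square}
If $2\le p\le p_1$ or $p_G\le p<\infty$, then for all $\eps>0$ and $\la\ge1$,
\[
\|\cG_\la f\|_{L^p(G)}\lc_\eps\la^{d_2s_p+\gamma(p)+\eps}\|f\|_{L^p(G)}.
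\]
\end{theorem}

The proof uses the Euclidean local smoothing theorem in dimension $d_1+1$, from a recent preprint of OpenAI \cite{OAI}; see also the exposition \cite{Wa}. We state it as Theorem~A in Section~\ref{sec:euclid} and use only its statement. All our upper bounds depend on it. Theorem~\ref{thm:lower} does not.

\subsubsection*{On the methods}
We do not use a parametrix for the wave equation on $G$. Instead we work in the mixed norm $L^p_x(L^2_u)$; Riesz means in mixed norms were first studied by M\"uller \cite{Mu89}. Returning to $L^p(G)$ costs exactly the $d_2s_p$ derivatives that the center contributes to $ds_p$. What remains is a vector-valued square function estimate for twisted Laplacians on $\R^{d_1}$. For Bochner--Riesz means of a single twisted Laplacian, see Lee and Ryu \cite{LR}.

Mehler's formula turns this estimate into one for free Schr\"odinger waves. The norm is $L^2$ along the lines $t\mapsto((t-\ka J)x,t)$ and $L^p$ across them. These lines are mutually skew, so the Euclidean square function theory does not apply. Local smoothing does apply after H\"older's inequality along the lines, at the price of a power of the radius of the ball on which it is used. This price is acceptable where the square function is small. Where it is large, we first localize to a small ball by a two-ends argument of the kind introduced by Wolff \cite{Wo,LW}.

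The localization discards wave packets, and this destroys pointwise bounds on the data. We therefore need local smoothing for data that are bounded only in a local $L^2$ sense. We derive it from Theorem~A and refined decoupling \cite{GIOW} by restarting the evolution at a typical time. The pairing of refined decoupling with Kakeya bounds follows Wang and Wu \cite{WW}. Related square function estimates have been obtained by Temur \cite{Te}, who uses the proof of Theorem~A.

Theorem~\ref{thm:lower} is a Nikodym-type construction in the manner of Fefferman \cite{Fe}, Bourgain \cite{Bo} and Minicozzi--Sogge \cite{MiSo}. The new point is that Jacobi fields on $\bbH_n$ involve both $t$ and $\tan(t/2)$. The Pad\'e approximants of the arctangent then produce a family of geodesics whose Jacobian vanishes to order $2d-1$. For lines in $\R^d$ the maximal order is $d-1$.

\subsubsection*{A guide through the paper}
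Section~\ref{sec:conseq} derives the multiplier theorems from Theorem~\ref{thm:square}. Sections~\ref{sec:local} and~\ref{sec:unit} reduce that theorem to a model estimate. Section~\ref{sec:euclid} contains the Euclidean input, and the model estimate is proved in Section~\ref{sec:key}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}.

From now on $m=d_1=2n$. Implicit constants may depend on $G$, $p$ and $\eps$. A constant $C$ in an exponent does not depend on $\eps$. A quantity is \emph{negligible} if it decays faster than every power of the large parameter.

\subsection*{Further directions and open problems}
We do not find the exact range in which $\alpha>ds_p$ suffices: a gap of size $O(d_2/d_1^2)$ remains between \eqref{eq:nec} and $p_G$. We also do not know whether $\frac1{4d}$ is the true threshold in Theorem~\ref{thm:lower}. Our argument does not give sharp local smoothing on $G$. Nor does it cover general M\'etivier groups, because it needs all eigenvalues of $J_\mu$ to have the same modulus.

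\section{Consequences of the square function estimate}\label{sec:conseq}

The results of \cite[\S\S2--3]{MNSS} hold on every Carnot group. Suppose that $p\ge2$, $\alpha_0\ge\frac12$, and $\|\cG_\la f\|_p\lc\la^{\alpha_0-1/2}\|f\|_p$ for all $\la\ge1$. By \cite[Prop.~2.1]{MNSS},
\[
\|F(\sqrt L)\|_{p\to p}\lc\|F\|_{L^2_\alpha}\qquad(\alpha>\alpha_0)
\]
for $F$ supported in a fixed compact subinterval of $(0,\infty)$. It is shown in \cite[\S2]{MNSS} that the Bochner--Riesz and Riesz means of order $\nu>\alpha_0-\frac12$ are then uniformly bounded on $L^p$. It is also shown there, using \cite[Thm.~I.19]{COSY}, that \eqref{eq:mult} holds for $\alpha>\alpha_0$ and all exponents strictly between $p'$ and $p$. Our conditions on $\alpha$ are strict inequalities, so we may apply the last statement with a slightly larger $p$.

For $p\ge p_G$ we have $d_2s_p+\gamma(p)=ds_p-\frac12$. This gives Theorem~\ref{thm:mult} and Corollary~\ref{cor:BR}. For $p\le p_1$ the exponent in Theorem~\ref{thm:square} is $(2d_2-1)s_p$, and between $p_1$ and $p_G$ we interpolate. The excess of the resulting exponent over $\nu_d(p)$ is piecewise linear in $s_p$. Its values at
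\[
s_p=0,\quad\tfrac1{2d},\quad\tfrac1{2d_1+2},\quad s_{p_G}
\qquad\text{are}\qquad
0,\quad\tfrac{2d_2-1}{2d},\quad\tfrac{d_2}{2d_1+2},\quad0.
\]
The second is the largest, because $(d_2-1)(d_1+1-d_2)\ge0$. This gives Theorem~\ref{thm:allp}.

Theorem~\ref{thm:square} is trivial for $p=2$. By interpolation we may assume in Sections~\ref{sec:local}--\ref{sec:key} that $p=p_1$ or $p_G\le p<\infty$.

\section{Reduction to twisted Laplacians}\label{sec:local}

Let $f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}du$. Then $(F(L)f)^\mu=F(L^\mu)f^\mu$, where $L^\mu$ is a twisted Laplacian, and
\[
(f*\cK)^\mu(x)=\int f^\mu(y)\,\cK^\mu(x-y)\,e^{\frac i2\ip{J_\mu x}y}dy.
\]
We recall the standard formulas \cite{Th}. The operator $H^\mu=L^\mu/|\mu|$ has eigenvalues $2j+n$, $j\in\N$. Its spectral projections correspond to the kernels
\[
\cK^\mu(x)=(2\pi)^{-n}|\mu|^n\ell_j(\tfrac12|\mu||x|^2),\qquad \ell_j(r)=L_j^{n-1}(r)e^{-r/2}.
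\]
The operator $e^{-i\tau H^\mu}$ has the Mehler kernel
\begin{equation}\label{eq:mehler}
\Big(\frac{|\mu|}{4\pi i\sin\tau}\Big)^n
\exp\Big(\tfrac i4\big(|\mu|\cot\tau\,|x-y|^2+2\ip{J_\mu x}y\big)\Big).
\end{equation}

\begin{proposition}\label{prop:twisted}
Let $\zeta\in C_c^\infty((0,\infty))$, $\la,M>0$, $k=\la^2/M$, $0<T\le\pi/2$ and $kT\gc1$. With both $\mu$-integrals taken over $M\le|\mu|\le2M$,
\begin{multline*}
\Big\|\Big(\int\frac1T\int_{-T}^T\big|e^{-i\tau H^\mu}\zeta(\la^{-2}L^\mu)f^\mu\big|^2d\tau\,d\mu\Big)^{1/2}\Big\|_{L^p(\R^m)}\\
\lc(kT)^{\gamma(p)+\eps}\Big\|\Big(\int|f^\mu|^2d\mu\Big)^{1/2}\Big\|_{L^p(\R^m)}.
\end{multline*}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:square}, given Proposition~\ref{prop:twisted}]
By \cite[Lemma~3.2]{MNSS}, which rests on finite propagation speed, we may assume that $f$ is supported where $|x|+|u|\le1$. Decompose dyadically in the central frequency, $|\mu|\sim M$, and let $\cG_{\la,M}$ be the corresponding square functions. Only $M\lc\la^2$ occur.

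\emph{Step 1: a mixed norm estimate.} We claim that for all $g$,
\begin{equation}\label{eq:mixed}
\|\cG_{\la,M}g\|_{L^p_x(L^2_u)}\lc\la^{\gamma(p)+\eps}\|g\|_{L^p_x(L^2_u)}.
\end{equation}
Fix $|\mu|\sim M$, put $T_0=M/\la$, and let
\[
b(t,\nu)=e^{it\sqrt{|\mu|\nu}}\chi(t\sqrt{|\mu|\nu}/\la),\qquad
B(t,\tau)=\frac1{2\pi}\int b(t,\nu)e^{i\tau\nu}d\nu.
\]
Choose $\zeta=1$ on $[\frac1{16},4]$. For $1\le t\le 2$,
\[
b(t,H^\mu)g^\mu(x)=\int B(t,\tau)W(\tau)\,d\tau,\qquad
W(\tau)=e^{-i\tau H^\mu}\zeta(\la^{-2}L^\mu)g^\mu(x).
\]
The substitution $\omega=\sqrt{|\mu|\nu}$ and Plancherel's theorem show that the kernel $B$ defines an operator from $L^2(\R)$ to $L^2([1,2])$ of norm $O(T_0^{-1/2})$. Here one first separates variables in $\chi(t\omega/\la)$ by a Fourier series. For $|\tau|\ge CT_0$, integration by parts gives $|B(t,\tau)|\lc_Nk(k|\tau|)^{-N}$, and $kT_0=\la$. Therefore
\[
\int_1^2|b(t,H^\mu)g^\mu(x)|^2dt\lc_N\sum_{j\ge0}\frac{2^{-jN}}{2^jT_0}\int_{|\tau|\le2^jT_0}|W(\tau)|^2d\tau.
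\]
Since $|W|$ has period $\pi$, we may replace $2^jT_0$ by $T=\min\{2^jT_0,\pi/2\}$. Then $1\lc kT\le2^j\la$, and \eqref{eq:mixed} follows from Proposition~\ref{prop:twisted} and Plancherel's theorem in $u$.

Suppose that $g$ is supported where $u$ lies in a cube of side $h$. Bernstein's inequality in $u$, \eqref{eq:mixed} and H\"older's inequality give
\begin{equation}\label{eq:slab}
\|\cG_{\la,M}g\|_p\lc(Mh)^{d_2s_p}\la^{\gamma(p)+\eps}\|g\|_p.
\end{equation}
With $g=f$ and $h=2$, this can be summed over $M\le\la$.

\emph{Step 2: the range $\la\le M\lc\la^2$.} The convolution kernel at time $t$ is a constant multiple of
\[
\int e^{i\mu\cdot u}\eta_0(|\mu|/M)\,|\mu|^n\sum_{j}b(t,2j+n)\,\ell_j(\tfrac12|\mu||x|^2)\,d\mu,
\]
where $\eta_0$ is the dyadic cutoff and only $j\lc\la^2/M$ contribute. By the Laguerre recurrences, $r\ell_j(r)$ and $r\ell_j'(r)$ are combinations of $\ell_{j-1},\ell_j,\ell_{j+1}$ with coefficients $O(1+j)$. Also $|\ell_j|\lc(1+j)^{n-1}$. Thus each derivative in $\mu$ produces a factor $O(\la/M)$, and each multiplication by $|x|^2$ produces a factor $O(\la^2/M^2)$. The kernel is therefore
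\[
O_N\big(\la^C(1+M|x|/\la+M|u|/\la)^{-N}\big),
\]
with $C$ independent of $N$. It is negligible in $L^1$ outside $|x|+|u|\le h$, where $h=\la^{1+\eps}/M$.

Split $f$ into pieces for which $u$ lies in a cube of side $h$. Since $[x,y]=[x-y,y]$ and $|y|\le1$ on the support of $f$, the image of each piece is supported over a fixed dilate of its cube, up to negligible errors. So \eqref{eq:slab} holds for $f$ itself with $Mh=\la^{1+\eps}$. There are $O(\log(2+\la))$ values of $M$ in this range, and the theorem follows.
\end{proof}

\section{Reduction to unit scales}\label{sec:unit}

Fix a small constant $c>0$, a parameter $0<\ka\le2$, and the sets
\[
B_0=\{|x|<c/2\},\qquad\cA=\{1\le|y|\le9\},\qquad\cT=\{t:1\le t^2+\ka^2\le5\}.
\]
For $1\le|\mu|\le2$ define
\[
S_\mu f(x,t)=\int_{\R^m}e^{i\la(|\mu|t|x-y|^2+2\ka\ip{J_\mu x}y)}f(y)\,dy.
\]
For a finite family $f=(f_\io)$ we write $|f|=(\sum_\io|f_\io|^2)^{1/2}$, and norms of $f$ are norms of $|f|$. All constants are independent of $\ka$ and of the number of indices.

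\begin{proposition}\label{prop:model}
If $\la\ge1$, $1\le|\mu_\io|\le2$, and each $f_\io$ is supported in $\cA$, then
\[
\la^{m/2}\Big\|\Big(\sum_\io\int_\cT|S_{\mu_\io}f_\io(\cdot,t)|^2dt\Big)^{1/2}\Big\|_{L^p(B_0)}\lc\la^{\gamma(p)+\eps}\|f\|_p.
\]
\end{proposition}

The same bound then holds with an integral over $\mu$ in place of the sum. To see this, approximate $\mu$ by a step function and expand in an orthonormal basis.

\begin{proof}[Proof of Proposition~\ref{prop:twisted}, given Proposition~\ref{prop:model}]
By Hulanicki's theorem \cite{Hu}, $\zeta(L)$ has a Schwartz kernel. Hence $\zeta(\la^{-2}L^\mu)$ has kernel
\[
\la^m\cK_\mu(\la(x-y))\,e^{\frac i2\ip{J_\mu x}y},
\]
with $\cK_\mu$ in a bounded subset of the Schwartz space. The same is true of $e^{-i\tau H^\mu}\zeta(\la^{-2}L^\mu)$ for $|\tau|\lc1/k$, so these $\tau$ contribute a bounded operator.

Now let $\ka/2\le|\tau|\le\ka$, where $\ka\in2^{-\N}T$ and $\ka\ge1/k$. Composing with \eqref{eq:mehler}, we find that the kernel of $e^{-i\tau H^\mu}\zeta(\la^{-2}L^\mu)$ is \eqref{eq:mehler} times
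\[
\int\cK_\mu(w)\,e^{\frac{i|\mu|\cot\tau}{4\la^2}|w|^2}\,
e^{-\frac i{2\la}\ip{(|\mu|\cot\tau-J_\mu)(x-y)}w}\,dw.
\]
We have $|\mu\cot\tau|\lc\la^2$, and $|\mu|\cot\tau-J_\mu$ is a similarity of ratio $|\mu|/|\sin\tau|\sim M/\ka$. So this factor is a Schwartz function of $(x-y)/r_0$, uniformly in $\mu$ and $\tau$, where $r_0=\la\ka/M$.

The part of the kernel where $|x-y|^2\lc\ka/M$ is dominated by a fixed $L^1$-normalized function of $x-y$. Split the rest smoothly into dyadic annuli $2r\le|x-y|\le8r$, and rescale each to $r=1$. Put
\[
\Lambda=\frac{Mr^2}{4\ka}=\frac{k\ka}4\Big(\frac r{r_0}\Big)^2,\qquad t=\ka\cot\tau.
\]
Then $t\in\cT$ and $|dt|\sim|d\tau|/\ka$. The rescaled kernel is $\Lambda^{m/2}a_{\mu,\tau}(x-y)$ times the kernel of $S_{\mu/M}$ with parameter $\Lambda$. The amplitude $a_{\mu,\tau}$ is supported in $2\le|x|\le8$, and its derivatives are $O_N((1+r/r_0)^{-N})$.

Cover $\R^m$ by boundedly overlapping translates $x_0+B_0$. On each of them only $y\in x_0+\cA$ matter. Translating $x$ and $y$ by $x_0$ changes the phase by a function of $x$ plus a function of $y$, and a Fourier series removes the amplitude. Proposition~\ref{prop:model} thus bounds the contribution of $(\ka,r)$ by
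\[
(\ka/T)^{1/2}\Lambda^{\gamma(p)+\eps}(1+r/r_0)^{-N}.
\]
The sum over dyadic $r$ and $\ka$ is $O((kT)^{\gamma(p)+\eps})$.
\end{proof}

\section{Euclidean estimates}\label{sec:euclid}

Note that $p_1=2(m+1)/m$ is the critical exponent for the wave equation on $\R^{m+1}$.

\begin{thmA}[\cite{OAI}; see {\cite[Thm.~1.2]{Wa}}]
For $\phi\in C_c^\infty(\R^{m+1}\setminus\{0\})$, $\Omega\ge2$ and $\eps>0$,
\[
\|e^{-it\sqrt{-\Delta}}\phi(D/\Omega)F\|_{L^{p_1}(\R^{m+1}\times[1,2])}\lc\Omega^\eps\|F\|_{L^{p_1}(\R^{m+1})}.
\]
\end{thmA}

In this section the numbers $a_\io$ lie in a fixed compact subset of $(0,\infty)$. For a family $f=(f_\io)$ of functions on $\R^m$ put $U(t)f=(e^{it\Delta/a_\io}f_\io)$. Let $P_N=\varphi(D/N)$, where $N\ge2$ and $\varphi$ is a smooth function equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. With $Q$ ranging over the unit lattice cubes, set
\[
\|f\|_{q,*}=\big\|(\|f\|_{L^2(Q)})_Q\big\|_{\ell^q}.
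\]

\begin{lemma}\label{lem:schr}
For $2\le q\le p_1$ and $b>1$,
\[
\|U(\pm t)P_Nf\|_{L^q(\R^m\times[1,b])}\lc_bN^\eps\|f\|_q.
\]
\end{lemma}

\begin{proof}
By interpolation, conjugation and a rescaling of the $a_\io$, it suffices to treat $q=p_1$, the plus sign and $b=2$. By the Marcinkiewicz--Zygmund theorem, Theorem~A holds for $\ell^2$-valued functions. Apply it to
\[
F_\io(x,u)=e^{i\Omega a_\io u}\psi(u)\,(P_Nf_\io)(\sqrt{2\Omega}\,x),
\]
where $0\ne\widehat\psi\in C_c^\infty(\R)$ and $\Omega$ is a large fixed power of $N$. For $|\zeta|\lc1$ and $|\xi|\lc N$,
\[
\sqrt{(\Omega a_\io+\zeta)^2+2\Omega|\xi|^2}=\Omega a_\io+\zeta+|\xi|^2/a_\io+O(N^4/\Omega),
\]
and the derivatives of the error obey the same bound. Hence
\[
e^{-it\sqrt{-\Delta}}F_\io=e^{i\Omega a_\io(u-t)}\psi(u-t)\,(e^{it\Delta/a_\io}P_Nf_\io)(\sqrt{2\Omega}\,x)+E_\io.
\]
Here $|E_\io|$ is at most the convolution of $|F_\io|$ with a kernel that is independent of $\io$ and $t$ and has $L^1$ norm $O(N^C/\Omega)$. The lemma follows.
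\end{proof}

We next expand $P_Nf_\io=\sum c_T\phi_T$ in a tight frame of wave packets
\[
\phi_T(x)=e^{i\xi\cdot x}\psi(x-z),\qquad T=(\io,\xi,z),\quad\xi\in\Z^m,\ |\xi|\lc N,\quad z\in\pi\Z^m,
\]
where $\psi$ now denotes a Schwartz function on $\R^m$ with $\widehat\psi$ supported in $[-1,1]^m$. Let $v_T(x,t)=e^{-it\Delta/a_\io}\phi_T(x)$. For $1\le t\le2$ it decays rapidly in $|x-x_T(t)|$, where $x_T(t)=z-2t\xi/a_\io$. The \emph{tube} of $T$ is the set where $|x-x_T(t)|\le N^{\eps_1}$, with $\eps_1>0$ small depending on $\eps$. A \emph{cell} is the product of a unit cube and a time interval of length $1/N$. After parabolic rescaling, the refined decoupling theorem reads as follows.

\begin{thmB}[{\cite[Thm.~4.2]{GIOW}}]
Let $q_0=2+4/m$ and fix $\io$. Let $\bbT$ be a set of wave packets with $|c_T|\sim\beta$ and with $z$ in a ball of radius $O(N)$. Let $Y\subset\R^m\times[1,2]$ be a union of cells, each of which meets at most $H\ge1$ of their tubes. Then
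\[
\int_Y\Big|\sum_{T\in\bbT}c_Tv_T\Big|^{q_0}\lc N^\eps H^{q_0/2-1}\beta^{q_0}\,\#\bbT.
\]
\end{thmB}

\begin{lemma}\label{lem:typical}
There is $p_*=p_*(m)>2$ such that if $\|f\|_{\infty,*}\le1$ and $v(t)=U(-t)P_Nf$, then
\[
\int_1^2\Big(\|v(t)\|_{p_1,*}^{p_1}+\|v(t)\|_{p_*}^{p_*}\Big)dt\lc N^\eps\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $\omega(x)=(1+|x|)^{-m-1}$, and define
\[
\rho_\io(x,t)=\sum_{\xi,z}|c_T|^2\,\omega(x-x_T(t)),\qquad\rho=\sum_\io\rho_\io.
\]
Bessel's inequality gives $\sum_T|c_T|^2\lc\|f\|_2^2$, and $\sum_{\io,\xi}|c_T|^2\lc1$ for each $z$. So $\sum_T|c_T\phi_T|^2$ is bounded and has integral $O(\|f\|_2^2)$. A fixed portion of the mass of $v_T(\cdot,t)$ lies within distance $O(1)$ of $x_T(t)$, whence $\rho\lc\omega*\sum_T|c_Tv_T|^2$. Lemma~\ref{lem:schr}, applied to the family $(c_T\phi_T)_T$, now gives the Kakeya estimate
\begin{equation}\label{eq:kakeya}
\int_1^2\!\!\int\rho^{p_1/2}\,dx\,dt\lc N^\eps\|f\|_2^2.
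\end{equation}
By local orthogonality, $\|v(t)\|_{L^2(Q)}^2\lc\rho(x,t)$ for $x\in Q$. This bounds the first term in the lemma.

We next show that
\begin{equation}\label{eq:weighted}
\int_1^2\!\!\int|v_\io|^{q_0}\rho_\io^{1-q_0/2}\,dx\,dt\lc N^\eps\|f_\io\|_2^2.
\end{equation}
Work over a spatial cube of side $N$; each tube passes over $O(1)$ such cubes. By Cauchy--Schwarz, the square of any partial sum of $\sum c_Tv_T$ is at most $CN^m$ times the corresponding part of $\rho_\io$. At a point outside all of its tubes, the factor $N^m$ can be omitted. Since $\iint\rho_\io\lc\|f_\io\|_2^2$, we may ignore tubes at points that they miss. We may also ignore those packets over the cube whose coefficients are less than $N^{-C}$ times the largest one.

Sort the other packets into $O(\log N)$ classes with $|c_T|\sim\beta$. For each class, sort the cells according to the dyadic number $H$ of its tubes that they meet. On such a cell $\beta^2H\lc N^{C\eps_1}\rho_\io$. By Theorem~B, each pair $(\beta,H)$ contributes $O(N^\eps\beta^2\#\bbT)$, and \eqref{eq:weighted} follows.

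H\"older's inequality in $\io$ gives
\[
|v|^{q_0}\rho^{1-q_0/2}\le\sum_\io|v_\io|^{q_0}\rho_\io^{1-q_0/2}.
\]
Take $\vartheta=\frac{m+1}{m+3}$ and $p_*=\vartheta q_0=\frac{2(m^2+3m+2)}{m^2+3m}>2$. Then
\[
|v|^{p_*}=\big(|v|^{q_0}\rho^{1-q_0/2}\big)^\vartheta\big(\rho^{p_1/2}\big)^{1-\vartheta},
\]
and we conclude by \eqref{eq:kakeya}, \eqref{eq:weighted} and H\"older's inequality.
\end{proof}

\begin{proposition}\label{prop:amalgam}
If $\|f\|_{\infty,*}\le1$, then
\[
\int_1^2\|U(t)P_Nf\|_{p_1}^{p_1}dt\lc N^\eps\|f\|_2^2.
\]
\end{proposition}

\begin{proof}
Fix $2<q<p_1$, and let $\cC(N,b)$ be the best constant in
\[
\|U(t)P_Nf\|_{L^q(\R^m\times[1,b])}\le\cC(N,b)\,\|f\|_{\infty,*}^{1-2/q}\|f\|_2^{2/q}.
\]
The kernel bound gives $\|U(t)P_Nf\|_\infty\lc_bN^C\|f\|_{\infty,*}$. Hence $\cC(N,b)\lc_bN^C$, and it suffices to show $\cC(N,2)\lc N^\eps$ and then let $q$ approach $p_1$.

Let $\|f\|_{\infty,*}=1$, $\cM=\|f\|_2^2$, and $0<\eps'\ll\eps$. By Lemma~\ref{lem:typical} there is $t_0\in[1,2]$ for which $v=U(-t_0)P_Nf$ satisfies
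\[
\|v\|_{p_1,*}^{p_1}+\|v\|_{p_*}^{p_*}\lc N^{\eps'}\cM.
\]
We restart the evolution from this time: $U(t)P_Nf=U(t+t_0)P_{2N}v$. Let $A=N^\eps$, and write $v=v'+v''$, where $v'$ is the part with $|v|\le A$. Then $\|v'\|_q^q\lc A^{q-2}\cM$, so by Lemma~\ref{lem:schr} the contribution of $v'$ is $O(N^{2\eps}\cM^{1/q})$.

Let $v''_j$ be the restriction of $v''$ to the cubes with $2^{j-1}<\|v''\|_{L^2(Q)}\le2^j$. Then
\[
\|v_j''\|_2^2\lc N^{\eps'}\cM\min\{A^{2-p_*},\,2^{-j(p_1-2)}\}.
\]
Since $2<q<p_1$, it follows that
\[
\sum_{j\in\Z}2^{j(1-2/q)}\|v_j''\|_2^{2/q}\lc N^{\eps'}A^{-\sigma}\cM^{1/q},\qquad
\sigma=\frac{(p_*-2)(p_1-q)}{q(p_1-2)}>0.
\]
Applying the definition of $\cC$ to each $v_j''$ and taking $\eps'\le\sigma\eps/2$, we get
\[
\cC(N,b)\lc_bN^{2\eps}+N^{-\sigma\eps/2}\,\cC(2N,b+2).
\]
After $O(1/(\sigma\eps))$ iterations the polynomial bound finishes the proof.
\end{proof}

We shall use the proposition in the following form.

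\begin{corollary}\label{cor:ext}
Let $R\ge2$. Suppose that the $g_\io$ are supported in a fixed ball, and that $\|g\|_{L^2(\theta)}^2\lc|\theta|$ for all cubes $\theta$ of side $R^{-1/2}$. Define
\[
(\cE g)_\io(X,S)=\int e^{ia_\io(S|\xi|^2-2X\cdot\xi)}g_\io(\xi)\,d\xi.
\]
Then
\[
\int_{|X|+|S|\lc R}|\cE g|^{p_1}\,dX\,dS\lc R^\eps\|g\|_2^2.
\]
\end{corollary}

\begin{proof}
Multiplying $g_\io$ by $e^{ia_\io S_0|\xi|^2}$ and changing $R$ by a constant factor, we may assume that $R\le S\le2R$. Put $f(z)=g(R^{-1/2}z)$, $x=R^{1/2}X/S$ and $t=2R/S$. Completing the square gives
\[
|\cE g(X,S)|\sim R^{-m/2}|U(t)f(x)|,
\]
with $8a_\io$ in place of $a_\io$. Here $|x|,|z|\lc R^{1/2}$. For $N=CR^{1/2}$ with $C$ large, the kernels of $U(t)$ and $U(t)P_N$ differ negligibly in this region. Now apply Proposition~\ref{prop:amalgam}. We have $\|f\|_{\infty,*}\lc1$, $\|f\|_2^2=R^{m/2}\|g\|_2^2$ and $dX\,dS\sim R^{m/2+1}dx\,dt$. The powers of $R$ cancel because $mp_1/2=m+1$.
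\end{proof}

\section{The key estimates for the model operator}\label{sec:key}

We prove Proposition~\ref{prop:model}, assuming as we may that $\la$ is large. Put $K=\lceil\la^\eps\rceil$, and consider the scales $r=cK^{-j}$ with
\[
R=\la r\ge K^4,\qquad\delta=R^{-1/2}.
\]
An \emph{$r$-system} is a finite family $(\mu_\io,I_\io,f_\io)$ with the following properties:
\begin{itemize}
\item $1\le|\mu_\io|\le2$, and $I_\io$ is an interval of length $r$ in the $c$-neighborhood of $\cT$;
\item $f_\io$ is supported in the $2\sqrt m\,\delta$-neighborhood of $\cA$;
\item for every cube $\theta$ of side $\delta$,
\begin{equation}\label{eq:cube}
\sum_\io\|f_\io\|_{L^2(\theta)}^2\le|\theta|.
\end{equation}
\end{itemize}
Its mass and its square function are
\[
\cM=\sum_\io\|f_\io\|_2^2\lc1,\qquad
\cN(x)=\Big(\la\sum_\io\int_{I_\io}|S_{\mu_\io}f_\io(x,t)|^2dt\Big)^{1/2}.
\]
Subsets of $B_0$ are measured with $\dx=\la^mdx$, and $|X|$ denotes this measure. Put $a_\io=|\mu_\io|$ and $A_\io(t)=t-\ka J_{\mu_\io}/a_\io$. This matrix is a similarity of ratio $\sqrt{t^2+\ka^2}\sim1$, and
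\begin{equation}\label{eq:flat}
|S_{\mu_\io}f(x,t)|=\Big|\int e^{i\la a_\io(t|y|^2-2\ip{A_\io(t)x}y)}f(y)\,dy\Big|.
\end{equation}

\subsection{The estimate on a single ball}

\begin{lemma}\label{lem:ball}
For every $r$-system and every $X\subset B_0$ of diameter at most $r$,
\[
\int_X\cN^{p_1}\dx\lc\la^\eps R^{d_*/m}\cM.
\]
If $r=c$, then $d_*$ may be replaced by $d_2$.
\end{lemma}

\begin{proof}
After translating $x$ and $y$ as in Section~\ref{sec:unit}, we may assume that $|x|\le r$ on $X$. Let $h=\min\{\delta,\delta^2/r\}$. Divide the indices into groups, so that within a group the vectors $\mu_\io/a_\io$ lie in a cap of diameter $h$ and the $I_\io$ lie in an interval of length $O(\max\{r,\delta\})$. The number of groups is
\[
\Gamma\lc\frac{h^{1-d_2}}{\max\{r,\delta\}}=
\begin{cases}R^{d_2/2},&r\le\delta,\\R^{d_2-1}r^{d_2-2},&r\ge\delta.\end{cases}
\]
Thus $\Gamma\lc R^{d_*-1}$ always, and $\Gamma\lc R^{d_2-1}$ if $r=c$. Since $p_1/2=1+1/m$, H\"older's inequality over the groups costs $\Gamma^{1/m}$. It remains to prove the bound $\la^\eps R^{1/m}\cM$ for one group.

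If $r\le\delta$, let $t_\io$ be the center of $I_\io$. If $r>\delta$, let all $t_\io$ equal one point of one of the intervals. In both cases $|t-t_\io|\lc r$ on $I_\io$, and the matrices $A_\io=A_\io(t_\io)$ lie within $O(h)$ of one of them, say $A$. In \eqref{eq:flat}, absorb $e^{i\la a_\io t_\io|y|^2}$ into $f_\io$ and substitute
\[
\xi=A_\io^\top y,\qquad t=t_\io+(t_\io^2+\ka^2)s.
\]
The phase becomes $\la a_\io$ times
\[
s|\xi|^2-2\ip{x+sA^\top x}\xi-2s\ip{(A_\io-A)^\top x}\xi,\qquad|s|\lc r.
\]
Let $g_\io(\xi)$ be the transformed functions. They satisfy the hypothesis of Corollary~\ref{cor:ext}, by \eqref{eq:cube} and because $\|A_\io-A\|\lc\delta$.

The last term of the phase contributes a factor $e^{iw\cdot\xi}$, where $w=w_\io(x,s)$ satisfies $|w|\lc\la r^2h\le1$. Expand this factor in a Taylor series. By Minkowski's inequality it suffices to treat each family $\xi^\alpha g$ without the factor, with a bound $C^{|\alpha|}$. So we may omit the last term.

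The map $(x,s)\mapsto\la(x+sA^\top x,s)$ is injective, has Jacobian comparable to $\la^{m+1}$, and takes values in a ball of radius $O(R)$. H\"older's inequality in $\la s$ and Corollary~\ref{cor:ext} give
\[
\int_X\cN^{p_1}\dx\lc R^{1/m}\int_{|X'|+|S|\lc R}|\cE g(X',S)|^{p_1}dX'dS\lc\la^\eps R^{1/m}\cM.\qedhere
\]
\end{proof}

\subsection{Localization of large values}

\begin{lemma}\label{lem:twoends}
Let $R\ge K^5$. Given an $r$-system and a set $X\subset B_0$ of diameter at most $r$, there is a partition of $X$ into sets $X_B$ of diameter at most $r/K$, and there are $(r/K)$-systems with masses $\cM_B$ and square functions $\cN_B$, such that $\sum_B\cM_B\lc\cM$ and
\[
\int_X\cN\,\dx\lc\sum_B\int_{X_B}\cN_B\,\dx+K^CR^{-\frac{m-1}4}\cM^{1/2}|X|.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: wave packets.} Tile $\R^m$ by cubes $\theta$ of side $\delta$ with centers $y_\theta$. Choose real bump functions $\psi_\theta$ adapted to $2\theta$ with $\sum\psi_\theta^2=1$. Let $t_\io$ be the center of $I_\io$, and put $w=r\delta=(\la\delta)^{-1}$. Fourier series on the cubes $2\theta$ give $f_\io=\sum c_T\phi_T$, where $T=(\io,\theta,z)$ and
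\[
\phi_T(y)=(2\delta)^{-m/2}\psi_\theta(y)\,e^{i\la a_\io(2z\cdot y-t_\io|y|^2)},\qquad z\in\tfrac{\pi w}{2a_\io}\Z^m.
\]
We keep only the cubes with $\psi_\theta f_\io\ne0$, and we have $\sum_z|c_T|^2=\|\psi_\theta f_\io\|_2^2$. Let $\Phi_T=\la^{1/2}S_{\mu_\io}\phi_T$. Integrating by parts in \eqref{eq:flat}, we get for $t\in2I_\io$
\[
|\Phi_T(x,t)|\lc_N\la^{1/2}\delta^{m/2}\Big(1+\frac{|V_T(x,t)|}w\Big)^{-N},
\]
where $V_T(x,t)=A_\io(t)x-z-(t-t_\io)y_\theta$. Note that
\begin{equation}\label{eq:V}
V_T(x,t)-V_T(x',t')=(t-t')(x-y_\theta)+A_\io(t')(x-x'),
\end{equation}
and that $|x-y_\theta|\sim1$ for $x\in B_0$. In particular
\begin{equation}\label{eq:norm}
\|\Phi_T(x,\cdot)\|_{L^2(2I_\io)}^2\lc\la\delta^mw=\delta^{m-1}.
\end{equation}
We say that $T$ \emph{meets} $(x,t)$ if $t\in2I_\io$ and $|V_T(x,t)|\le Kw$, and that $T$ meets $x$ if this holds for some $t$. The packets not meeting $(x,t)$ contribute a negligible multiple of $\|f_\io\|_2$ there. Since $R\ge K^5$, we have $Kw\ll r/K$.

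\emph{Step 2: a Bessel inequality.} Let $x,x'\in X$ with $|x-x'|\ge r/K$. Fix $\io$, and let $\bbT$ be the set of packets with index $\io$ that meet both points. We claim that for $g\in L^2(I_\io)$,
\begin{equation}\label{eq:bessel}
\sum_{T\in\bbT}|\ip{\Phi_T(x,\cdot)}g|^2\lc K^C\delta^{m-1}\|g\|_2^2.
\end{equation}
Let $\chi_\io\ge0$ be a bump function adapted to $2I_\io$ and equal to $1$ on $I_\io$. It suffices to bound the Gram matrix of the functions $\Phi_T(x,\cdot)$ in $L^2(\chi_\io dt)$. The Fourier transform of $\Phi_T(x,\cdot)$ is supported in $\la a_\io(|x-y_\theta|^2+O(\delta))$, and $1/r\le\la\delta$. So the entry for $T,\tilde T$ is negligible unless both packets meet $(x,t)$ for some common $t$ and
\[
|x-y_{\tilde\theta}|=|x-y_\theta|+O(K\delta).
\]

Fix $T$. By \eqref{eq:V}, the time $t$ is determined up to $O(Kw)$. Suppose that $\tilde T$ also meets $(x',t')$. Then
\begin{equation}\label{eq:join}
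(t-t')(x-y_{\tilde\theta})+A_\io(t')(x-x')=O(Kw).
\end{equation}
Taking lengths gives
\[
|t-t'|\,|x-y_\theta|=|x-x'|\sqrt{t'^2+\ka^2}+O(Kw).
\]
The first term on the right has Lipschitz constant at most $c$ in $t'$. So, once the sign of $t-t'$ is chosen, $t'$ is determined up to $O(Kw)$. Moreover $|t-t'|\gc r/K$. Now \eqref{eq:join} determines $y_{\tilde\theta}$ up to $O(K^2\delta)$, and then $\tilde z$ is determined up to $O(K^2w)$.

Each row of the Gram matrix therefore has $O(K^{4m})$ entries that are not negligible, and $\#\bbT\le\la^C$. Schur's test and \eqref{eq:norm} prove \eqref{eq:bessel}.

\emph{Step 3: assigning packets to cubes.} Partition $X$ into its intersections $X_B$ with $O(K^m)$ grid cubes $B$ of diameter $r/K$. By duality there are $g_\io(x,\cdot)\in L^2(I_\io)$ with $\sum_\io\|g_\io(x,\cdot)\|_2^2\le1$ and
\[
\cN(x)=\sum_Tc_T\ip{\Phi_T(x,\cdot)}{g_\io(x,\cdot)}.
\]
Let $g_T(x)$ be the inner product here if $T$ meets $x$, and $0$ otherwise. Put
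\[
b_{T,B}=\int_{X_B}|g_T|\,\dx.
\]
Choose a cube $B(T)$ that maximizes $b_{T,B}$, and write $T\sim B$ if $\operatorname{dist}(B,B(T))\le r/K$. Each $T$ is related to $O(1)$ cubes. By maximality, Cauchy--Schwarz and \eqref{eq:bessel},
\begin{align*}
\sum_T\Big(\sum_{B\not\sim T}b_{T,B}\Big)^2
&\lc K^m\sum_T\sum_{B\not\sim T}b_{T,B}\,b_{T,B(T)}\\
&\le K^m\iint_{\substack{x,x'\in X\\|x-x'|\ge r/K}}\sum_T|g_T(x)||g_T(x')|\,\dx\,\dx'
\lc K^C\delta^{m-1}|X|^2.
\end{align*}
Since $\sum_T|c_T|^2=\cM$, the pairs $T\not\sim B$ contribute $O(K^CR^{-(m-1)/4}\cM^{1/2}|X|)$ to $\int_X\cN\,\dx$.

\emph{Step 4: the new systems.} Divide each $I_\io$ into $K$ intervals $I'$ of length $r/K$. For each $B$, form a family indexed by the pairs $(\io,I')$, with parameter $\mu_\io$, interval $I'$ and function
\[
f_{\io,I',B}=\sum c_T\phi_T.
\]
The sum is over those $T\sim B$ with index $\io$ that meet a point of $X_B\times I'$. Up to negligible errors, the pairs $T\sim B$ contribute at most the integral over $X_B$ of the square function of this family.

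By \eqref{eq:V}, for fixed $B$ each $T$ is used for $O(1)$ intervals $I'$. Thus the mass of the family is $O(\sum_{T\sim B}|c_T|^2)$, and these masses add up to $O(\cM)$. For the same reason \eqref{eq:cube} holds up to a constant for cubes of side $\delta$, and hence for cubes of side $K^{1/2}\delta$. The supports have grown by at most $2\sqrt m\,\delta$, which the larger value $K^{1/2}\delta$ accommodates. After division by a constant, each family is an $(r/K)$-system.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}

Let $p\ge p_G$. Let $\mathfrak B(r)$ be the best constant in
\begin{equation}\label{eq:ind}
\int_X\cN\,\dx\le\mathfrak B(r)\,|X|^{1/p'}\cM^{1/p},
\end{equation}
for all $r$-systems and all $X\subset B_0$ of diameter at most $r$. Trivially $\cN^2\lc R\cM$ and $|X|\lc R^m$, so $\mathfrak B(r)\lc K^C$ when $R<K^5$.

Suppose that $R\ge K^5$, and put $Y=|X|/\cM$. The right side of \eqref{eq:ind} is then $\mathfrak B(r)\cM Y^{1-1/p}$. There are two cases.

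\emph{Case I: $Y\ge R^{p(m-1)/4}$.} By \eqref{eq:exponents},
\[
Y^{\frac1{p_1}-\frac1p}\ge R^{\frac{(p-p_1)(m-1)}{4p_1}}\ge R^{\frac{d_*}{mp_1}}.
\]
So Lemma~\ref{lem:ball} and H\"older's inequality give
\[
\int_X\cN\,\dx\lc\la^\eps R^{\frac{d_*}{mp_1}}\cM Y^{1-\frac1{p_1}}\le\la^\eps\cM Y^{1-\frac1p}.
\]

\emph{Case II: $Y<R^{p(m-1)/4}$.} Apply Lemma~\ref{lem:twoends}. Since $\cM\lc1$, the last term there is $O(K^C\cM Y^{1-1/p})$. By H\"older's inequality the sum over $B$ is $O(\mathfrak B(r/K)|X|^{1/p'}\cM^{1/p})$.

Altogether $\mathfrak B(r)\lc\mathfrak B(r/K)+K^C$. There are at most $1/\eps$ steps, so $\mathfrak B(c)\lc\la^{C\eps}$.

Now let $f$ be as in Proposition~\ref{prop:model}, with $|f|\le1$. Covering $\cT$ by $O(1)$ intervals of length $c$ turns a constant multiple of $f$ into a $c$-system. Thus \eqref{eq:ind} is a restricted weak type estimate on $L^p$. The kernel is bounded and all sets are bounded, so dyadic pigeonholing gives the strong type estimate with a logarithmic loss. The left side in Proposition~\ref{prop:model} is comparable to
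\[
\la^{\frac m2-\frac12-\frac mp}\|\cN\|_{L^p(\dx)}=\la^{ms_p-\frac12}\|\cN\|_{L^p(\dx)}.
\]
This proves the proposition for $p\ge p_G$.

For $p=p_1$ we use Lemma~\ref{lem:ball} with $r=c$ in place of \eqref{eq:ind}. Since $s_{p_1}=\frac1{mp_1}=\frac1{2m+2}$, the resulting exponent is
\[
ms_{p_1}-\tfrac12+d_2s_{p_1}=(d_2-1)s_{p_1}=\gamma(p_1).
\]
This completes the proof of Proposition~\ref{prop:model}, and hence of Theorem~\ref{thm:square}.\qed

\section{A necessary condition on the Heisenberg group}\label{sec:lower}

Let $G=\bbH_n$ with $n\ge2$. Identify $\R^{2n}$ with $\C^n$ so that $J_1$ is multiplication by $i$, and let $\ip\cdot\cdot$ be the real inner product. The curves
\[
\gamma_{a,b,u_0}(t)=\big(a+e^{it}b,\ u_0+\tfrac12|b|^2t+\tfrac12\ip{ia}{e^{it}b}\big),\qquad a,b\in\C^n,\quad u_0\in\R,
\]
are geodesics of speed $|b|$. They minimize length on intervals shorter than $2\pi$, see \cite{Ga}. Let $\gamma_0$ be the one with $(a,b,u_0)=(0,e_1,0)$.

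\subsection{A degenerate family of geodesics}

\begin{lemma}\label{lem:jacobi}
There is a family $\gamma_y$, $y\in\R^{2n}$, whose parameters $(a,b,u_0)$ are affine in $y$ and equal $(0,e_1,0)$ at $y=0$, such that the Jacobian of $(t,y)\mapsto\gamma_y(t)$ along $y=0$ vanishes to order exactly $4n+1$ at $t=0$.
\end{lemma}

\begin{proof}
Let $(V_x,V_u)$ be the variation of $\gamma_0$ in the parameter direction $(\alpha,\beta,\omega)$, so that $V_x=\alpha+e^{it}\beta$. Put $\sigma=\tan(t/2)$. Direct calculation gives
\begin{align*}
V_u-\tfrac12\ip{ie^{it}e_1}{V_x}&=\omega-\tfrac12\operatorname{Im}\beta_1+t\operatorname{Re}\beta_1+\ip{i\alpha_1}{e^{it}}=:P(t),\\
\ip{V_x}{e^{it}e_1}&=P'(t),\\
\frac{e^{-it/2}}{\cos(t/2)}(V_x)_j&=(\alpha_j+\beta_j)+i\sigma(\beta_j-\alpha_j)=:Y_j,\qquad2\le j\le n.
\end{align*}
For $|t|\le1$, the $2n$ real linear forms on the left are a basis of the annihilator of $\dot\gamma_0(t)$. The function $P$ is an arbitrary element of
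\[
\mathcal P=\operatorname{span}\{1,t,\cos t,\sin t\},
\]
and $Y\in\R^{2n-2}$ is an arbitrary affine function of $\sigma$. Up to a nonvanishing factor, the Jacobian is the determinant $\Delta(t)$ of $2n$ columns of the form $(P,P',Y)$.

Let $\mathbf e_1,\dots,\mathbf e_{2n-2}$ be the standard basis of $\R^{2n-2}$, and put $\mathbf e_0=\mathbf e_{2n-1}=0$. With $P=t-\sin t$ and $Q_k\in\mathcal P$, we take the columns
\[
(P,P',0)\qquad\text{and}\qquad(Q_k,Q_k',\mathbf e_k-\sigma\mathbf e_{k+1}),\quad0\le k\le2n-2.
\]
We have $\sum_k\sigma^k(\mathbf e_k-\sigma\mathbf e_{k+1})=0$, and the vectors with $k\ge1$ form a unipotent matrix. Hence
\[
\Delta(t)=\pm\sum_{k=0}^{2n-2}\sigma^k\,(PQ_k'-P'Q_k).
\]

For $Q=1$, $Q=1+\cos t$ and $Q=\sin t$, the function $(1+\sigma^2)(PQ'-P'Q)$ equals
\[
-2\sigma^2,\qquad-2t\sigma,\qquad t(1-\sigma^2)-2\sigma,
\]
respectively. So $(1+\sigma^2)\Delta$ can be any combination of these three functions whose coefficients are polynomials in $\sigma$ of degree at most $2n-2$. Since $n\ge2$, the coefficient of $t$ can be any polynomial of degree at most $2n$. The multiples of $\sigma^2$ supply $2n-1$ further dimensions, because $t$ is not a rational function of $\sigma$. Thus $\Delta$ ranges over a space of dimension at least $4n$.

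Every such $\Delta$ is $O(t^2)$, because $P=O(t^3)$. Imposing $4n-1$ linear conditions, we find a nonzero $\Delta$ that is $O(t^{4n+1})$. Finally, $\cos^{2n-2}(t/2)\Delta$ is a linear combination of $e^{ijt}$ and $te^{ijt}$ with $|j|\le n$. It therefore solves a linear differential equation of order $4n+2$ with constant coefficients, and cannot vanish to higher order.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

By duality we may take $p>2$. Suppose that $(1-L)_+^\nu$ is bounded on $L^p$. Choose $t_1\in(0,1)$ so that the Jacobian in Lemma~\ref{lem:jacobi} is nonzero at $t=-t_1$.

\emph{Step 1: an oscillatory integral operator.} Let $a_0,a_1\ge0$ be bump functions with small supports, positive at $t_1/2$ and at $1$, respectively. Define
\[
T_\la=a_1(D_u/\la)\,F(L),\qquad F(E)=\int a_0(\tau)\,e^{i\tau(\la^2-E)/\la}\,d\tau.
\]
We have $F(E)=c_\nu\int(R-E)_+^\nu F^{(\nu+1)}(R)\,dR$, where $F^{(\nu+1)}$ is the Weyl fractional derivative. Since $0\notin\operatorname{supp}a_0$, this derivative is $\la^{-\nu-1}$ times a fixed Schwartz function of $(R-\la^2)/\la$. Dilation invariance then gives
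\begin{equation}\label{eq:Tnorm}
\|T_\la\|_{p\to p}\lc\la^\nu.
\end{equation}

By \eqref{eq:mehler}, with $\theta=\mu\tau$, the convolution kernel of $T_\la$ is an integral in $(\mu,\theta)$. It has a smooth amplitude of size $\la^{n+1}$ and phase $\la\Psi$, where
\[
\Psi=\mu\big(u+\tfrac14|x|^2\cot\theta\big)+\theta/\mu.
\]
The critical point is given by
\[
\mu|x|=2\sin\theta,\qquad4u=|x|^2\Big(\frac\theta{\sin^2\theta}-\cot\theta\Big).
\]
At $(x,u)=\gamma_0(-t_1)^{-1}\gamma_0(0)$ it is $(\mu,\theta)=(1,t_1/2)$. The Hessian determinant is $4(\theta\cot\theta-1)/\mu^4\ne0$. The critical value is $\theta|x|/\sin\theta$, which is the Carnot--Carath\'eodory distance $\mathrm d$ from the origin to $(x,u)$ \cite{Ga}. By stationary phase, for $z$ near $\gamma_0(0)$ and $z'$ near $\gamma_0(-t_1)$, the integral kernel of $T_\la$ is
\[
\la^ne^{i\la\mathrm d(z',z)}\big(b(z',z)+O(\la^{-1})\big),
\]
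where $b$ and $\mathrm d$ are smooth and $b\ne0$.

\emph{Step 2: test functions.} Put
\[
\delta=\la^{-1/2},\qquad W=\la^{-1/4},\qquad h=W^{1/(4n+1)}.
\]
Let $y$ run through a maximal $\delta$-separated subset of $\{|y|\le W\}$, which has about $(W/\delta)^{2n}$ elements. For a small constant $c_0$, let $Z_y'$ and $Z_y$ be the Euclidean $c_0\delta$-neighborhoods of the arcs
\[
\gamma_y([-t_1-c_0,-t_1+c_0])\qquad\text{and}\qquad\gamma_y([h/2,h]),
\]
respectively. By the choice of $t_1$, the sets $Z_y'$ have bounded overlap.

Write $z_y=\gamma_y(0)$ and $z_y'=\gamma_y(-t_1)$. The function
\[
\mathrm d(z',z)-\mathrm d(z',z_y)-\mathrm d(z_y',z)+\mathrm d(z_y',z_y)
\]
vanishes when $z'$ and $z$ lie on $\gamma_y$. So does its gradient. Indeed, by the triangle inequality, $z\mapsto\mathrm d(z',z)-\mathrm d(z_y',z)$ has an extremum at such points, and the same argument applies in $z'$. The function is therefore $O(c_0^2/\la)$ on $Z_y'\times Z_y$. Hence
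\[
f_y=e^{-i\la\mathrm d(\cdot,z_y)}\mathbf 1_{Z_y'}\qquad\text{satisfies}\qquad
|T_\la f_y|\gc\la^n\delta^{2n}=1\quad\text{on }Z_y.
\]

\emph{Step 3: compression.} Let $E=\bigcup_yZ_y$, and use tubular coordinates $(t,v)$ around $\gamma_0$, with $v\perp\dot\gamma_0(t)$. Since $W^2=\delta$, the points of $Z_y$ satisfy $t\sim h$ and
\[
v=\mathcal J(t)y+O(\delta),
\]
where $\mathcal J(t)$ is the normal part of $\partial_y\gamma_y(t)$ at $y=0$. By Lemma~\ref{lem:jacobi}, $|\det\mathcal J(t)|\sim h^{4n+1}=\delta/W$. The matrix $\mathcal J(t)$ is bounded, so all its singular values are $\gc\delta/W$. The error $O(\delta)$ thus enlarges the cross-sections of $E$ by only a constant factor, and
\[
|E|\lc h^{4n+2}W^{2n}=h^{2d}W^{2n}.
\]
Now H\"older's inequality, \eqref{eq:Tnorm} and the Marcinkiewicz--Zygmund theorem give
\[
hW^{2n}\lc\int_E\sum_y|T_\la f_y|^2
\lc|E|^{2s_p}\la^{2\nu}\Big\|\sum_y|f_y|^2\Big\|_{p/2}
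\lc h^{4ds_p}\la^{2\nu}W^{2n}.
\]
Since $h=\la^{-1/(8d-4)}$, letting $\la\to\infty$ yields $2\nu\ge(4ds_p-1)/(8d-4)$.\qed

\end{document}
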